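\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathbb M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Coarse quotients of arbitrary Banach spaces]{Every Banach Space Has $c_0$ or $\ell_p$ as a Coarse Quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every infinite-dimensional Banach space can be mapped onto $c_0$ or onto some $\ell_p$, $1\le p<\infty$, by a Lipschitz mapping that is both a coarse and a uniform quotient mapping. Thus Tsirelson's theorem has no counterpart for these quotients, and the separable quotient problem has a positive answer in the coarse and uniform categories. The proof uses a version of Krivine's theorem for blocks of unbounded dimension.
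\end{abstract}
\maketitle

\section{Introduction}

Two classical questions in the linear theory ask how simple a quotient of an infinite-dimensional Banach space can be made. The first is whether there is always a quotient isomorphic to $c_0$ or to some $\ell_p$. Tsirelson's space \cite{Ts} shows that there is not. The second asks only for an infinite-dimensional separable quotient. This is the separable quotient problem of Banach and Mazur (see \cite{Mu}). Its answer is positive for dual spaces \cite{ADK}, but a recent preprint \cite{OAI} shows that the general statement is independent of ZFC, relative to the consistency of a measurable cardinal (see also \cite{Ar}). Both questions make sense for the nonlinear quotients introduced by Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS} and by Zhang \cite{Zh}:

\begin{definition}
Let $f:X\to Y$ be a mapping between Banach spaces, and let $B(x,r)$ denote a closed ball. We call $f$ a \emph{uniform quotient mapping} if it is uniformly continuous and for each $r>0$ there is $s>0$ with
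$$B(f(x),s)\subset f(B(x,r))\quad\text{for all }x\in X.$$
We call $f$ a \emph{coarse quotient mapping} if its modulus of continuity is finite and there is $K\ge0$ with the following property: for each $s>0$ there is $r>0$ such that $B(f(x),s)$ lies in the $K$-neighborhood of $f(B(x,r))$ for all $x\in X$. In these cases $Y$ is a \emph{uniform quotient}, respectively a \emph{coarse quotient}, of $X$.
\end{definition}

Much of the work on these mappings shows that they are rigid. For instance, the uniform and coarse quotients of $L_p$ ($1<p<\infty$) and of $\ell_p$ ($1<p\le2$) are just the linear ones \cite{BJLPS,LR,Zh}. Some special spaces have more. Ribe \cite{Ri} found a reflexive space that is uniformly homeomorphic to its sum with $\ell_1$. Johnson, Lindenstrauss and Schechtman \cite{JLS} showed that the $2$-convexified Tsirelson space is uniformly homeomorphic to its sum with $\ell_2$. By \cite{JLPS}, a separable space containing $\ell_1$ has every separable Banach space as a Lipschitz quotient.

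In this article we answer both questions positively for uniform and coarse quotients. We show that \emph{every infinite-dimensional Banach space, separable or not, has $c_0$ or some $\ell_p$, $1\le p<\infty$, as a uniform and coarse quotient} (Theorem \ref{main}). The mapping is Lipschitz, and it falls short of being a Lipschitz quotient mapping only by a logarithmic factor at small distances. Embeddings behave differently: Baudier, Lancien and Schlumprecht \cite{BLS} proved that neither $c_0$ nor any $\ell_p$ coarsely embeds into Tsirelson's original space.

In section 2 we find $p$, together with operators from $X$ onto $\ell_p^m$, $m\in\N$, any $M$ of which combine as in an $\ell_p$-sum. No linear mapping can make use of all of them at once. In section 3 we build a nonlinear mapping on a large ball that uses only boundedly many at each point. In section 4 these mappings are glued over all scales. All spaces are real.

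\section{Krivine's theorem for large blocks}

Our goal in this section is Theorem \ref{linear}, which is the linear part of the argument. A \emph{$\lambda$-copy} of $\ell_q^k$ is a space at Banach--Mazur distance at most $\lambda$ from $\ell_q^k$, and $S_E$ is the unit sphere of $E$. We need two known results. The first is the second stabilization principle of Odell, Rosenthal and Schlumprecht \cite{ORS}, which goes back to work of Milman.

\begin{theorem}\label{stab}
Given $C,\eps>0$ and $k\in\N$ there is $n\in\N$ with the following property. If $E$ is an $n$-dimensional space with a basis of constant at most $C$ and $\phi:E\to\R$ is $C$-Lipschitz, then $\phi$ has oscillation less than $\eps$ on the unit sphere of some $k$-dimensional block subspace.
\end{theorem}

The second is Krivine's theorem \cite{Kr}, with identically distributed blocks (see \cite{Le,AOST}).

\begin{theorem}\label{krivine}
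Let $\|\cdot\|$ be a $1$-unconditional and $1$-spreading norm on $c_{00}$. There is $q\in[1,\infty]$ such that for all $n\in\N$ and $\eps>0$ some finite scalar sequence $c$ of norm one satisfies
$$(1+\eps)^{-1}\|a\|_q\le\|(a_1c,a_2c,\dots,a_nc)\|\le(1+\eps)\|a\|_q\qquad(a\in\R^n).$$
\end{theorem}

We will need the same exponent inside each block and between the blocks, and the blocks must have unbounded dimension. To arrange this we combine the stabilized blocks of \cite{ORS} with a minimality argument in the spirit of Krivine and Maurey \cite{KM}.

Let $Z$ be an infinite-dimensional Banach space and $\mathrm{Lip}(Z)$ the set of real Lipschitz functions on $Z$. Identify $z\in S_Z$ with the evaluation $\phi\mapsto\phi(z)$, and let $\cS$ be the closure of $S_Z$ in the product space $\R^{\mathrm{Lip}(Z)}$. The set $\cS$ is compact. We call its elements \emph{types} and write $\tau(\phi)=\lim_{z\to\tau}\phi(z)$. Types are linear and commute with $\max$ and $\min$. If $\phi$ is Lipschitz, so is $w\mapsto\lim_{z\to\tau}\phi(w+tz)$. Hence for $c\in\R^n$ we may define
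$$(c\cdot\tau)(\phi)=\lim_{z_1\to\tau}\cdots\lim_{z_n\to\tau}\phi\Big(\sum_{i=1}^nc_iz_i\Big),\qquad \|c\|_\tau=(c\cdot\tau)(\|\cdot\|).$$

\begin{definition}
A nonempty closed set $K\subset\cS$ is \emph{$q$-thick} if the following holds. Whenever $\phi\in\mathrm{Lip}(Z)$ and $\tau(\phi)<0$ for all $\tau\in K$, then for every $k$ and $\eps>0$ the function $\phi$ is negative on the unit sphere of some $(1+\eps)$-copy of $\ell_q^k$ in $Z$. A type $\tau$ is $q$-thick if $\{\tau\}$ is.
\end{definition}

The $q$-thick types clearly form a closed set.

\begin{lemma}\label{point}
Every $q$-thick closed set $K$ contains a $q$-thick type.
\end{lemma}

\begin{proof}
Suppose not. Then each $\tau\in K$ has a function $\phi$ with $\tau(\phi)<-1$ which, for some $k$ and $\eps$, is not negative on the sphere of any $(1+\eps)$-copy of $\ell_q^k$. By compactness we get finitely many such functions $\phi_1,\dots,\phi_r$, with a common $k$ and $\eps$, such that $\tau(\min_i\phi_i)<-1$ for all $\tau\in K$. As $K$ is $q$-thick, $\min_i\phi_i<-1$ on the spheres of almost isometric copies of $\ell_q^n$ with $n$ as large as we wish. Applying Theorem \ref{stab} $r$ times, we pass to a $k$-dimensional block subspace on whose sphere each $\phi_i$ has oscillation less than $1$. This subspace is a $(1+\eps)$-copy of $\ell_q^k$ and some $\phi_i$ is negative on its sphere, a contradiction.
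\end{proof}

\begin{lemma}\label{select}
Let $\tau$ be a $q$-thick type, $k,n\in\N$ and $\eps>0$.
\begin{enumerate}
\item[(a)] Let $\Phi\subset\mathrm{Lip}(Z)$ be totally bounded for the supremum norm over $S_Z$. Every closed subspace of finite codimension contains a $(1+\eps)$-copy $E$ of $\ell_q^k$ such that $|\phi(z)-\tau(\phi)|\le\eps$ for $\phi\in\Phi$ and $z\in S_E$.
\item[(b)] Let $\Phi$ be finite. There are $(1+\eps)$-copies $E_1,\dots,E_n$ of $\ell_q^k$ such that $|\phi(\sum_ic_iz_i)-(c\cdot\tau)(\phi)|\le\eps$ for $\phi\in\Phi$, $c\in[-1,1]^n$ and $z_i\in S_{E_i}$.
\item[(c)] The type $\tau$ is symmetric, that is, $\lim_{z\to\tau}\phi(-z)=\tau(\phi)$. The norm $\|\cdot\|_\tau$ is $1$-unconditional and $1$-spreading. If $\|c\|_\tau=1$, then $c\cdot\tau$ is a $q$-thick type.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $\Phi$ is finite. If the codimension is $d$, apply the definition to $\max_{\phi\in\Phi}|\phi-\tau(\phi)|-\eps$ in dimension $k(d+1)$. A subspace of $\ell_q^{k(d+1)}$ of codimension at most $d$ contains $k$ disjointly supported nonzero vectors.

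(b) Let $\phi_{c,i}(w)$ be the iterated limit of $\phi(w+\sum_{l>i}c_lz_l)$ in $z_{i+1},\dots,z_n$. Once $E_1,\dots,E_{i-1}$ are chosen, apply (a) with $\eps/n$ to the functions $z\mapsto\phi_{c,i}(w+c_iz)$. Here $c\in[-1,1]^n$ and $w$ ranges over the compact set of sums $\sum_{l<i}c_lz_l$ with $z_l\in S_{E_l}$. The value of $\tau$ at such a function is $\phi_{c,i-1}(w)$, so the errors add up to at most $\eps$.

(c) Symmetry follows from (a), because $S_E=-S_E$. It gives the assertions about $\|\cdot\|_\tau$, and in particular $\|c\|_\tau\ge\max_i|c_i|$. Let $c\in\R^n$ with $\|c\|_\tau=1$, and apply (b) to a finite set $\Phi$ containing the norm of $Z$. Choose $T_i:\ell_q^k\to E_i$ with $\|a\|\le\|T_ia\|\le(1+\eps)\|a\|$ and put $T=\sum_ic_iT_i$. If $\|a\|=1$, then $Ta$ is within $n\eps$ of one of the sums in (b). So for small $\eps$ the operator $T$ is almost an isometry, and on the sphere of its range every $\phi\in\Phi$ is as close as we wish to $(c\cdot\tau)(\phi)$. Hence $c\cdot\tau$ belongs to $\cS$ and is $q$-thick.
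\end{proof}

\begin{proposition}\label{fixed}
There is $q\in[1,\infty]$ such that for every $M\in\N$ some $q$-thick type $\sigma$ satisfies
\begin{equation}\label{outer}
\tfrac12\|a\|_q\le\|a\|_\sigma\le2\|a\|_q\qquad(a\in\R^M).
\end{equation}
\end{proposition}

\begin{proof}
Call a nonempty closed set $K\subset\cS$ invariant if $c\cdot\tau\in K$ whenever $\tau\in K$ and $\|c\|_\tau=1$. By Dvoretzky's theorem $\cS$ is $2$-thick. By Lemmas \ref{point} and \ref{select}(c), the $2$-thick types therefore form an invariant set. Zorn's lemma gives a minimal invariant subset $K$ of it.

Fix $\tau\in K$ and let $q$ be given by Theorem \ref{krivine} for $\|\cdot\|_\tau$. Since $\|a\|_{c\cdot\tau}=\|(a_1c,\dots,a_nc)\|_\tau$, for all $n$ and $\eps$ there is $\sigma\in K$ such that $\|\cdot\|_\sigma$ and $\|\cdot\|_q$ agree on $\R^n$ up to a factor $1+\eps$.

We claim that $K$ is $q$-thick. Let $\phi$ be negative at every type in $K$. By compactness these values are at most $-\delta$ for some $\delta>0$. With $\sigma$ as above, Lemma \ref{select}(b) gives unit vectors $z_1,\dots,z_n$ such that, uniformly for $\|a\|_\sigma=1$, the numbers $\|\sum_ia_iz_i\|$ and $\phi(\sum_ia_iz_i)$ are as close as we wish to $1$ and to $(a\cdot\sigma)(\phi)$. The last number is at most $-\delta$, because $a\cdot\sigma\in K$. So the span of the $z_i$ is an almost isometric copy of $\ell_q^n$ on whose sphere $\phi$ is negative. This proves the claim.

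By Lemmas \ref{point} and \ref{select}(c), the $q$-thick types in $K$ form an invariant set. By minimality every type in $K$ is $q$-thick, including the types $\sigma$ found above.
\end{proof}

For $1\le p\le\infty$ and $M\in\N$, let $\cZ_{p,M}$ be the space of sequences $z=(z_m)_{m\ge1}$, $z_m\in\ell_p^m$, whose first coordinates $z_m(1)$ converge and for which
$$\|z\|=\sup_{|A|\le M}\big\|(\|z_m\|_p)_{m\in A}\big\|_p<\infty .$$
A \emph{move} is an element of $\cZ_{p,M}$ with at most $M$ nonzero terms.

\begin{theorem}\label{linear}
Let $X$ be an infinite-dimensional Banach space such that $X^*$ does not contain $\ell_1$. There is $p\in[1,\infty]$ such that for every countable family $(M_\nu)$ of positive integers there are operators $J_\nu:X\to\cZ_{p,M_\nu}$ with the following properties.
\begin{enumerate}
\item[(i)] $\|J_\nu\|\le6$.
\item[(ii)] For every move $h\in\cZ_{p,M_\nu}$ there is $x\in X$ with $\|x\|\le8\|h\|$, $J_\nu x=h$, and $J_\mu x=0$ for all $\mu\ne\nu$.
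\end{enumerate}
\end{theorem}

\begin{proof}
Apply Proposition \ref{fixed} to $Z=X^*$, and let $p$ be conjugate to $q$. Let $\sigma_\nu$ be a $q$-thick type satisfying \eqref{outer} with $M=M_\nu$. For a scalar sequence $t=(t_1,\dots,t_r)$, possibly empty, put
$$N_{\nu,t}(w)=\lim_{z_1\to\sigma_\nu}\cdots\lim_{z_r\to\sigma_\nu}\Big\|w+\sum_it_iz_i\Big\|.$$
This function is convex, $1$-Lipschitz and even. By convexity and the symmetry of the types,
\begin{equation}\label{convex}
N_{\nu,t}(w)\ge\max(\|w\|,\|t\|_{\sigma_\nu}),\qquad \lim_{z\to\sigma_\mu}N_{\nu,t}(w+sz)\ge N_{\nu,t}(w).
\end{equation}

List the pairs $(\nu,m)$, $m\in\N$, as $(\nu_n,m_n)$, $n\ge1$. We choose inductively $2$-copies $E_n\subset X^*$ of $\ell_q^{m_n}$ and increasing finite-dimensional subspaces $V_n\subset X$, starting with $V_0=\{0\}$. Write $W_n=E_1+\dots+E_n$. Using Lemma \ref{select}(a), choose $E_n\subset V_{n-1}^\perp$ so that
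\begin{equation}\label{step}
\Big|N_{\nu,t}(w+f)-\lim_{z\to\sigma_{\nu_n}}N_{\nu,t}(w+\|f\|z)\Big|\le2^{-n}
\end{equation}
for all $w\in W_{n-1}$ and $f\in E_n$ of norm at most $4$, all $\nu\in\{\nu_1,\dots,\nu_n\}$, and all $t\in[0,4]^r$ with $r\le M_\nu$. Then choose $V_n$ so that $\|w\|\le2\|w|_{V_n}\|$ for $w\in W_n$.

Let $f=\sum_nf_n$ be a finite sum with $f_n\in E_n$. Let $A$ be a set of at most $M_\nu$ indices $n$ with $\nu_n=\nu$, and put $t=(\|f_n\|)_{n\in A}$. We claim that
\begin{equation}\label{estimates}
\|t\|_q\le4\|f\|,\qquad\text{and}\qquad\|f\|\le3\|t\|_q\ \text{ if }f_n=0\text{ for }n\notin A.
\end{equation}
The first inequality is a block version of Schreier unconditionality \cite{Od}.

Put $w_n=f_1+\dots+f_n$, $t^n=(\|f_l\|)_{l\in A,\,l>n}$ and $\alpha_n=N_{\nu,t^n}(w_n)$. Note that $\alpha_n=\|f\|$ for large $n$. Suppose first that $\|f\|=1$. Since $f$ and $w_n$ agree on $V_n$, we have $\|w_n\|\le2$ and $\|f_n\|\le4$. For $n\in A$, \eqref{step} gives $|\alpha_n-\alpha_{n-1}|\le2^{-n}$. For the other $n>\min A$, \eqref{step} and \eqref{convex} give $\alpha_n\ge\alpha_{n-1}-2^{-n}$. Hence
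$$1\ge\alpha_{\min A-1}-1\ge\|t\|_{\sigma_\nu}-1,$$
and so $\|t\|_q\le4$. Suppose next that $f$ is supported in $A$ and $\|t\|_q=1$. Then $\alpha_0\le2$, and $\alpha_n=\alpha_{n-1}$ for $n\notin A$. Induction with \eqref{step} and \eqref{convex} gives $\|w_n\|\le\alpha_n\le3-2^{-n}$. This proves \eqref{estimates}.

Choose $T_n:\ell_q^{m_n}\to E_n$ with $\|a\|\le\|T_na\|\le2\|a\|$. Define the $m_n$-th term of $J_{\nu_n}x$ to be the functional $a\mapsto(T_na)(x)$. The second inequality in \eqref{estimates} gives (i).

Let $h$ be a move. Let $A$ be the set of $n$ with $\nu_n=\nu$ and $h_{m_n}\neq0$, and let $l=\max A$. By the first inequality in \eqref{estimates},
$$\sum_{n\le l}T_na_n\longmapsto\sum_{n\in A}\langle h_{m_n},a_n\rangle$$
is a well-defined functional on $W_l$ of norm at most $4\|h\|$. By the choice of $V_l$ it is represented by some $x\in V_l$ with $\|x\|\le8\|h\|$. This $x$ is annihilated by $E_n$ for all $n>l$, so (ii) holds.

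It remains to make the first coordinates converge. By Rosenthal's theorem \cite{Ro}, for each $\nu$ the functionals $x\mapsto(J_\nu x)_m(1)$ converge weak$^*$ along a subsequence. Keep only this subsequence of terms, and keep the first $m$ coordinates of its $m$-th member. Properties (i) and (ii) are unaffected.
\end{proof}

\section{Quotient mappings on balls}

Write $Y_p=\ell_p$ for $p<\infty$ and $Y_\infty=c_0$. This section is devoted to the following statement, in which it is essential that $C$ does not depend on $R$.

\begin{proposition}\label{local}
For each $p\in[1,\infty]$ there is $C\ge1$ with the following property. For every $R>0$ there are $M\in\N$ and a $C$-Lipschitz mapping $F$ from the ball of radius $R+C$ in $\cZ_{p,M}$ into $Y_p$ such that $F(0)=0$ and, whenever $\|z\|\le R$ and $y\in Y_p$ has norm at most $1$, some move $h$ satisfies
$$\|h\|\le C,\qquad\|F(z+h)-F(z)-y\|\le\tfrac1{16}.$$
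\end{proposition}

We begin with $1<p<\infty$. The mapping has to ignore the small terms of $z$, since we have no control on their sum. Terms that are only partly ignored respond weakly to a move, and many of them together could mask the effect of a new term. We prevent this by combining the terms, one coordinate at a time, through a $K$-functional between a weighted $\ell_1$-norm and the $\ell_p$-norm.

\begin{lemma}\label{finitep}
Let $1<p<\infty$, $1/p+1/q=1$, $C_1=9+6p$ and $\rho\ge1$. There is $n_0\in\N$ such that for every $M>n_0$ and every infinite $\M\subset\N$ there is a $(2+8p)$-Lipschitz mapping $G$ from the ball of radius $\rho$ in $\cZ_{p,M}$ into $\ell_p$ with the following properties.
\begin{enumerate}
\item[(a)] $G(0)=0$, and $G(z)$ depends only on $(z_m)_{m\in\M}$.
\item[(b)] Let $\|z\|\le\rho-C_1$, and let $y^*\in S_{\ell_q}$ have positive part of norm at least $1/2$. There is a move $h$, supported on at most $n_0+1$ elements of $\M$, with $\|h\|\le C_1$ and $\langle y^*,G(z+h)-G(z)\rangle\ge1/3$.
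\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eps=(2\rho)^{-p}/12$ and $n_0=\lfloor(2\rho/\eps)^p\rfloor$. Then
\begin{equation}\label{small}
\eps\le\frac1{24},\qquad \eps^pn_0^{1/q}\le\eps(2\rho)^{p-1}=\frac1{24\rho}.
\end{equation}
All indices $m$ below belong to $\M$. Write $z_m=(u_m,a_m)$ with $u_m\in\R$ and $a_m\in\ell_p^{m-1}\subset\ell_p$. Put
$$t_m=|u_m|+\|a_m\|,\qquad\theta_m=(t_m^p-\eps^p)_+,\qquad A=\{m:t_m>\eps\}.$$
Since $t_m\le2\|z_m\|$ and $M>n_0$, we have $|A|\le n_0$. Call a sequence $w$ \emph{admissible} for $z$ if $0\le w_m\le\theta_m$ for all $m$ and $\|w\|_q\le1$. Define
$$G(z)_j=\max\Big\{\sum_mw_m|a_m(j)|:\ w\text{ admissible for }z\Big\}\qquad(j\in\N).$$
Then $G(z)$ is finitely supported and (a) holds.

To estimate the Lipschitz constant, let $z'$ be another point of the ball, and mark its data by primes. Fix $j$, let $w$ attain the maximum for $G(z)_j$, and put $w'_m=\min(w_m,\theta'_m)$. Then $w'$ is admissible for $z'$. If $w_m>w_m'$, then $m\in A$ and $w_m+\eps^p\le t_m^p$, so
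$$w_m-w'_m\le w_m+\eps^p-(t'_m)^p\le(w_m+\eps^p)\big(1-(t_m'/t_m)^p\big)\le p(w_m+\eps^p)\frac{|t_m-t'_m|}{t_m}.$$
By \eqref{small}, $\|(w_m+\eps^p)_{m\in A}\|_q\le2$. H\"older's inequality now gives
$$G(z)_j-G(z')_j\le\big\|(a_m(j)-a'_m(j))_{m\in A}\big\|_p+2p\Big\|\Big(|t_m-t'_m|\frac{a_m(j)}{t_m}\Big)_{m\in A}\Big\|_p .$$
Take the $\ell_p$-norm in $j$, and use $\|a_m\|\le t_m$ and $|t_m-t_m'|\le2\|z_m-z_m'\|$. We get
$$\|(G(z)-G(z'))_+\|\le(1+4p)\|z-z'\|.$$
Exchanging $z$ and $z'$ gives the stated constant.

We turn to (b). Let $P=\{j:y_j^*>0\}$. Choose a finitely supported $y\ge0$, vanishing off $P$, with $\|y\|_p=1$ and $\langle y^*,y\rangle\ge5/12$. Choose $m_0\notin A$ larger than every element of the support of $y$, and put $A'=A\cup\{m_0\}$. For each $j$ with $y_j>0$ take a maximizer $w^j$ for $G(z)_j$ such that $w^j_m=0$ when $m\le j$. Then increase its $m_0$-th entry until $\|w^j\|_q=1$. Put
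$$b_m(j)=y_j(w_m^j)^{q-1},$$
and $b_m(j)=0$ when $y_j=0$. Thus $b_m\in\ell_p^{m-1}$ and $\sum_{m\in A'}\|b_m\|^p=1$. Let $\eta_m=\|b_m\|$ for $m\in A$ and $\eta_{m_0}=2$, so that $\|\eta\|_p\le3$.

We define $z'=z+h$ by changing only the terms with $m\in A'$. Put $t'_m=t_m+\eta_m$ and $\lambda_m=(t_m/t'_m)^p$. For $j\in P$, move $a_m(j)$ away from $0$ by $b_m(j)$. For $j\notin P$, put $a'_m(j)=\lambda_ma_m(j)$. Then
$$\|a_m'\|\le\|a_m\|+\eta_m,\qquad\|a_m'-a_m\|\le\eta_m+(1-\lambda_m)t_m\le(1+p)\eta_m.$$
Hence we can move $u_m$ away from $0$, by at most $(2+p)\eta_m$, so that $|u'_m|+\|a'_m\|=t_m'$. It follows that $\|h\|\le3(3+2p)=C_1$.

No weight $\theta_m$ has decreased, and $\theta'_{m_0}\ge1$. So each $w^j$ is admissible for $z'$. Since $\sum_mw_m^jb_m(j)=y_j$, we obtain
$$G(z')_j\ge G(z)_j+y_j\qquad(j\in P).$$
Now let $j\notin P$, and let $w'$ be a maximizer for $G(z')_j$. It is supported in $A'$, and $\lambda_mw_m'\le t_m^p\le\theta_m+\eps^p$ there. The sequence $\min(\lambda_mw'_m,\theta_m)$ is admissible for $z$. Therefore
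$$G(z')_j\le G(z)_j+e_j,\qquad\text{where }e_j=\eps^p\sum_{m\in A'}|a_m(j)|.$$
By \eqref{small}, $\|e\|_p\le\eps^p(n_0^{1/q}\rho+\eps)\le1/12$. Since $y^*_j\le0$ off $P$, we conclude that $\langle y^*,G(z')-G(z)\rangle\ge5/12-1/12$.
\end{proof}

When $p=\infty$, a bounded sequence can have any number of large terms, so a different selection rule is needed. We keep only the last term that exceeds a moving level.

\begin{lemma}\label{infinitep}
Let $R>0$, $M\ge2R+5$, and let $\M\subset\N$ be infinite. There is a $6$-Lipschitz mapping $G:\cZ_{\infty,M}\to c_0$ with the following properties.
\begin{enumerate}
\item[(a)] $G(0)=0$, and $G(z)$ depends only on $(z_m)_{m\in\M}$.
\item[(b)] Let $\|z\|\le R$, $\delta>0$, and let $y$ be finitely supported with $0\le y\le1$. There is a move $h$, supported on at most $2R+5$ elements of $\M$, with $\|h\|\le8$ and $\|G(z+h)-G(z)-y\|\le3\delta$.
\end{enumerate}
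\end{lemma}

\begin{proof}
Put $N=\lceil R\rceil+1$. Split $\M$ into its least element $m_*$ and infinite sets $I_1,\dots,I_N,D_1,\dots,D_N$. Assign to each $n\in I_i$ a pair $(m(n),c_n)$, with $m(n)\in D_i$ and $c_n\in\mathbb Q^{m(n)}$, so that every such pair occurs for infinitely many $n\in I_i$. For $n\in I_i$ define
\begin{gather*}
\beta_i=|z_{m_*}(1)|+1-i,\qquad s_n=\big|z_n(1)-\lim_lz_l(1)\big|,\\
\alpha_n=\min\Big(s_n-\beta_i,\ \beta_i-\sup_{l\in I_i,\,l>n}s_l\Big)_+ .
\end{gather*}
Call $n$ \emph{active} if $\alpha_n>0$. Each $I_i$ contains at most one active index, and none if $\beta_i\le0$. Write $z_{m(n)}-c_n=(u_n,d_n)\in\R\oplus\ell_\infty^{m(n)-1}$, and put
$$o_n=\alpha_n-\|d_n\|-|u_n|,\qquad G(z)_j=\sup\big\{(o_n+d_n(j))_+:\ m(n)>j\big\}.$$
Only active indices contribute to the supremum, so $G(z)$ is finitely supported. Each $\alpha_n$ is $3$-Lipschitz, so $G$ is $6$-Lipschitz. Also (a) holds.

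Let $z$, $y$ and $\delta$ be as in (b), and choose $i_0\le N$ with $-1<\beta_{i_0}\le0$. Since $s_l\to0$, there is $n_0\in I_{i_0}$ such that $s_l\le1$ for all $l\ge n_0$ in $I_{i_0}$, the number $m(n_0)$ exceeds every element of the support of $y$, and $\|z_{m(n_0)}-c_{n_0}\|\le\delta$. Let $Q$ consist of $n_0$ and the indices that are active at $z$. It meets each $I_i$ at most once.

First increase $|z_{m_*}(1)|$ by $4$, and increase $s_n$ by $8$ for every $n\in Q$. Changing finitely many terms does not affect $\lim_lz_l(1)$. For each $n\in Q$ the number $\alpha_n$ increases by an amount between $2$ and $4$. A set $I_i$ that does not meet $Q$ may acquire one active index $n$, and then $\alpha_n\le4$.

Next, for each $n\in Q$, add the first $m(n)-1$ coordinates of $y$ to $d_n$. This changes $\|d_n\|$ by at most $1$. Finally, for every index $n$ that is now active, increase $|u_n|$ so that $o_n$ returns to its original value. The required increase lies in $[0,5]$. These changes do not interfere with one another, because distinct active indices use distinct sets $D_i$. Altogether we have made a move $h$ of norm at most $8$ with at most $2N+1\le2R+5$ nonzero terms.

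An active index outside $Q$ has its original $o_n$ and $d_n$, so it still contributes nothing. Put
$$\gamma_j=\max\{o_n+d_n(j):n\in Q,\ m(n)>j\},$$
computed at $z$, with $\max\emptyset=-\infty$. Then $G(z)_j=(\gamma_j)_+$ and $G(z+h)_j=(\gamma_j+y_j)_+$. On the support of $y$ the index $n_0$ gives $\gamma_j\ge-3\delta$. This proves (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Let $p=1$. Take a sequence $(y_m)$ that is dense in the unit ball of $\ell_1$, and put
$$F(z)=\sum_m(|z_m(1)|-1)_+\,y_m .$$
If $M>2(R+3)$, then at most $R+3$ summands are nonzero at each point of the ball of radius $R+3$, and $F$ is $1$-Lipschitz on that ball. Given $z$ and $y$, choose $m$ with $|z_m(1)|\le1$ and $\|y_m-y\|\le1/16$, and change $z_m(1)$ to $2$. So $C=3$ works.

Let $p=\infty$ and $M\ge4R+10$. Put $F=G_1-G_2$, where $G_1$ and $G_2$ come from Lemma \ref{infinitep} with the odd and the even integers as $\M$. Approximate $y$ by a finitely supported vector. Apply the lemma to its positive part for $G_1$ and to its negative part for $G_2$. So $C=12$ works.

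Let $1<p<\infty$. Since $\ell_p$ is uniformly smooth, there is an integer $\Lambda=\Lambda(p)\geq1$ with the following property. If $\|v\|\ge\Lambda$, $y^*$ is the norming functional of $v$, $\|d\|\le(2+8p)C_1$ and $\langle y^*,d\rangle\ge1/3$, then $\|v-d\|\le\|v\|-1/4$. Put $C=4C_1$, $\rho=16\Lambda(R+C)$ and $M=64\Lambda(n_0+1)$. Let $F_0=G_1-G_2$, where $G_1$ and $G_2$ come from Lemma \ref{finitep} with the odd and the even integers.

For $y^*\in S_{\ell_q}$, one of $y^*$ and $-y^*$ has positive part of norm at least $1/2$. So there is a move of norm at most $C_1$ that changes $F_0$ by a vector $d$ as above. Now let $\|z\|\le16\Lambda R$ and $\|y\|\le16\Lambda$. Make such moves repeatedly, each time for the norming functional of the current error $v=F_0(z)+y-F_0(z')$, where $z'$ is the current point. After at most $64\Lambda$ steps the error has norm less than $\Lambda$. The sum of these moves is a move of norm at most $16\Lambda C$, and we never leave the ball of radius $\rho$. Hence $F(z)=F_0(16\Lambda z)/(16\Lambda)$ has the required properties.
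\end{proof}

\section{Coarse quotient mappings onto $c_0$ and $\ell_p$}

We can now prove the main result. Slowly changing from one mapping to the next as the norm grows is a device that goes back to Ribe \cite{Ri}. We write $\log^+t=\log\max(t,1)$.

\begin{theorem}\label{main}
Let $X$ be an infinite-dimensional Banach space. There are a space $Y$, equal to $c_0$ or to $\ell_p$ for some $1\le p<\infty$, a Lipschitz mapping $f$ from $X$ onto $Y$, and $c>0$ such that
\begin{equation}\label{cover}
f(B(x,r))\supset B\Big(f(x),\frac{cr}{(1+\log^+(1/r))^2}\Big)\qquad(x\in X,\ r>0).
\end{equation}
In particular, $Y$ is both a uniform quotient and a coarse quotient of $X$.
\end{theorem}

\begin{proof}
Suppose first that $X^*$ contains $\ell_1$. By a theorem of Hagler and Johnson \cite{HJ} (see also \cite[Chapter XII]{Di}), either $X^*$ contains a weak$^*$-null sequence equivalent to the unit vector basis of $\ell_1$, or $X$ contains $\ell_1$. In the first case this sequence defines a linear surjection onto $c_0$. In the second case, a quotient map from $\ell_1$ onto $\ell_2$ is $2$-summing by Grothendieck's theorem, so it extends to $X$. Either way a linear $f$ will do.

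Assume now that $X^*$ does not contain $\ell_1$. Let $p$ be given by Theorem \ref{linear} and $C$ by Proposition \ref{local}. Put
$$Y=Y_p,\qquad D=8C,\qquad\kappa=\frac1{64D^2(1+2D)},\qquad\rho_n=e^{(n+1)/\kappa}\quad(n\ge0).$$
Let $M_n$ and $F_n$ come from Proposition \ref{local} with $R=6(\rho_n+2D)$. Theorem \ref{linear}, with the pairs $(k,n)$, $k,n\ge0$, as indices, gives operators $J_{k,n}:X\to\cZ_{p,M_n}$. Define
$$X_k=\bigcap_n\ker J_{k,n},\qquad|x|_k=\operatorname{dist}(x,X_k),\qquad f_{k,n}=F_n\circ J_{k,n}.$$
Since $\|J_{k,n}x\|\le6|x|_k$, the mapping $f_{k,n}$ is defined for $|x|_k\le\rho_n+2D$. On that set it is $D$-Lipschitz and satisfies $\|f_{k,n}(x)\|\le D|x|_k$.

The functions $\varphi_n(t)=(1-|\kappa\log^+t-n|)_+$, $n\geq 0$, form a partition of unity on $[0,\infty)$. At most two are nonzero at any point, $\varphi_n$ vanishes for $t\ge\rho_n$, and
$$\sum_n|\varphi_n(t)-\varphi_n(t')|\le\frac{2\kappa|t-t'|}{\max(1,\min(t,t'))}.$$
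Put
$$g_k(x)=\sum_n\varphi_n(|x|_k)f_{k,n}(x).$$
Then $g_k(0)=0$, and $g_k$ is invariant under translation by $X_k$.

Let $\|x-x'\|\le2D$, $t=|x|_k$ and $t'=|x'|_k$. If $\varphi_n(t)$ or $\varphi_n(t')$ is nonzero, then $f_{k,n}$ is defined at both points. Also $t'\le(1+2D)\max(1,\min(t,t'))$. Therefore
\begin{equation}\label{glue}
\Big\|g_k(x')-g_k(x)-\sum_n\varphi_n(t)\big(f_{k,n}(x')-f_{k,n}(x)\big)\Big\|\le\frac{\|x-x'\|}{32D}.
\end{equation}
In particular $g_k$ is $(D+1)$-Lipschitz.

Let $x\in X$ and $\|y\|\le1$. For each $n$ with $\varphi_n(|x|_k)\ne0$, take the move given by Proposition \ref{local} for $J_{k,n}x$ and $y$, and lift it by Theorem \ref{linear}(ii). Let $v$ be the sum of these lifts, of which there are at most two. Each lift is annihilated by all the other operators $J_{k',n'}$. So \eqref{glue} yields
\begin{equation}\label{unit}
\|v\|\le2D,\qquad v\in\bigcap_{k'\ne k}X_{k'},\qquad\|g_k(x+v)-g_k(x)-y\|\le\tfrac18 .
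\end{equation}

Finally put $r_k=2^{-k}(k+1)^{-2}$ and
$$f(x)=\sum_{k\ge0}r_k\,g_k(2^kx).$$
This mapping is Lipschitz, since $\sum_k2^kr_k<\infty$. Let $x\in X$ and $\|y\|\le r_k$. Apply \eqref{unit} to $2^kx$ and $y/r_k$, and divide the resulting vector by $2^k$. We get a vector $v$ of norm at most $2D2^{-k}$ that changes only the $k$-th summand, and
$$\|f(x+v)-f(x)-y\|\le r_k/8\le r_{k+1}.$$
Repeat this with the remaining error and $k+1,k+2,\dots$. As $X$ is complete and $f$ is continuous,
$$f\big(B(x,4D2^{-k})\big)\supset B(f(x),r_k)\qquad(x\in X,\ k\ge0).$$
This gives \eqref{cover} for $r\le1$. Iterating the case $r=1$ along segments of $Y$ gives it for $r\ge1$, with a smaller $c$, and shows that $f$ is onto.
\end{proof}

The first consequence is the nonlinear form of the separable quotient problem. No set-theoretic hypothesis is involved.

\begin{corollary}
Every infinite-dimensional Banach space has an infinite-dimensional separable Banach space as a uniform and coarse quotient.
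\end{corollary}

The exponent can be located by type and cotype. The next corollary extends to all weak Hilbert spaces the fact, which follows from \cite{JLS}, that $\ell_2$ is a uniform quotient of the $2$-convexified Tsirelson space.

\begin{corollary}
If an infinite-dimensional Banach space $X$ has type $r>1$ and cotype $s$, then $\ell_p$ is a uniform and coarse quotient of $X$ for some $p\in[r,s]$. If $X$ has type $r$ for all $r<2$ and cotype $s$ for all $s>2$, then one can take $p=2$.
\end{corollary}

\begin{proof}
The space $X^*$ has cotype $r/(r-1)$, and by Pisier's theorem \cite{Pi} it has type $s/(s-1)$. So it does not contain $\ell_1$, and the exponent $p$ in Theorem \ref{main} is the one from Theorem \ref{linear}. For the conjugate exponent $q$, the spaces $\ell_q^n$ embed uniformly into $X^*$. Hence $s/(s-1)\le q\le r/(r-1)$. Since $p$ does not depend on $r$ and $s$, the second assertion follows.
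\end{proof}

\begin{remark}
No $\ell_p$ with $1<p\le2$ can be left out of the list in Theorem \ref{main}. Indeed, by \cite{Zh} the coarse quotients of such an $\ell_p$ are linear quotients, and no other space in the list is a linear quotient of it.
\end{remark}

\begin{remark}
The logarithm in \eqref{cover} appears because the mappings at different small scales are added with summable weights. Our argument does not decide whether every infinite-dimensional Banach space has an infinite-dimensional separable Lipschitz quotient.
\end{remark}

\end{document}
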